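\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{exem}[theo]{Example}
\newtheorem{rema}[theo]{Remark}

\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}

\title[Singularities of fibers of Fano contractions]{An explicit bound for the singularities of fibers of Fano contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

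\begin{abstract}
We prove an effective form of Shokurov's conjecture on the singularities of Fano fibrations, for smooth total spaces and no boundary. Over a curve, a fiber of dimension $d$ has multiplicity at most $(d+1)^{2d}$ at each of its points, and the same constant controls every divisor over a base of any dimension. We deduce this from a comparison between the multiplicities of a divisor at two points of a fiber, which holds for birational contractions as well and does not depend on the dimension of the total space. Toric examples show that the constant cannot be replaced by a polynomial in $d$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex quasi-projective variety of dimension $n$. A \emph{Fano contraction} of $X$ is a projective surjective morphism $f\colon X\to Y$ with connected fibers onto a normal quasi-projective variety, such that $-K_X$ is $f$-ample. If $\dim Y<n$ the general fiber is a Fano manifold, and one would like to know how singular the other fibers can be.

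This is measured by the following invariant. Let $P$ be a prime divisor over $Y$, possibly exceptional. We set
\[
t_P:=\inf\left\{\frac{A_X(v)}{m}\ \Big|\ v \text{ a divisorial valuation of }\CC(X),\ v|_{\CC(Y)}=m\cdot\ord_P,\ m\geq 1\right\},
\]
where $A_X(v)$ is the log discrepancy. Thus $1-t_P$ is the coefficient of $P$ in the discriminant b-divisor of $f$. If $Y$ is a curve and $P$ is a point, $t_P$ is the log canonical threshold of the fiber $f^*P$.

Shokurov conjectured that $t_P$ is bounded below by a positive constant depending only on the dimension. His conjecture is stated more generally for $\epsilon$-lc log Calabi--Yau fibrations of Fano type (see \cite{BIR16}), and it was proved by Birkar in \cite{BIR23}. That proof gives no value for the constant, and explicit bounds are known in a few cases. In relative dimension one we have Ando's structure theorem for conic bundles \cite{AND85}, and the optimal result of Han, Jiang and Luo for canonical singularities \cite{HJL}. Mori and Prokhorov proved that multiple fibers of terminal del Pezzo fibrations of threefolds have multiplicity at most $6$ \cite{MP}. For toric fibrations, treated in \cite{BC}, Chen gave a bound which is doubly exponential in the relative dimension \cite{CHEN}. To our knowledge, no explicit bound has been given for non-toric fibrations of relative dimension at least three, even when $X$ is smooth.

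In this paper we solve this problem for smooth $X$, in every dimension.

\begin{theo}\label{main}
Let $f\colon X\to Y$ be a Fano contraction with $\dim Y<\dim X$, and let $P$ be a prime divisor over $Y$. Let $d$ be the dimension of the fiber of $f$ over a general point of the center of $P$. Then
\[
t_P\geq (d+1)^{-2d}.
\]
\end{theo}

The main ingredient is the following inequality, in which $f$ may be of fiber type, divisorial or small.

\begin{theo}\label{comparison}
Let $F$ be a fiber of dimension $d\geq 1$ of a Fano contraction $f\colon X\to Y$, and let $\iota$ be the least anticanonical degree of a rational curve in $F$. Let $D$ be an effective divisor on $X$ with $D\cdot C\leq 0$ for every curve $C\subseteq F$. Then for all $x,x'\in F$ we have
\[
\mult_xD\leq (d+2-\iota)^{\lfloor 2d/\iota\rfloor}\mult_{x'}D\leq (d+1)^{2d}\mult_{x'}D.
\]
\end{theo}

Applied to the divisor of a function on $Y$, this is an inequality of Izumi type whose constant depends only on $\dim F$. Over a curve it gives more than a bound on the threshold.

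\begin{coro}\label{curve}
Let $f\colon X\to Y$ be a Fano contraction onto a curve, with fibers of dimension $d\geq 1$, and let $y\in Y$. Then $f^*y$ has multiplicity at most $(d+1)^{2d}$ at every point, and in particular along every component. If every rational curve in this fiber has anticanonical degree greater than $2d/(k+1)$, for an integer $k\geq 1$, the bound improves to $(d+1)^k$.
\end{coro}

To pass from $x$ to $x'$ we use rational curves. Hacon and McKernan proved that the fibers of $f$ are rationally chain connected \cite{HM}, and we need to control the degree of the chains. When $Y$ is a point, the bound of Koll\'ar, Miyaoka and Mori \cite{KMM} is exponential in the dimension. We prove a linear bound for an arbitrary fiber.

\begin{prop}\label{chains}
Let $F$ be a fiber of dimension $d\geq1$ of a Fano contraction $f\colon X\to Y$. Any two distinct points of $F$ lie on a connected curve $\Gamma\subseteq F$ with rational components such that $-K_X\cdot\Gamma\leq 2d$.
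\end{prop}

The value $2d$ is attained by $(\PP^1)^d$. The constants in the other statements cannot be polynomial.

\begin{theo}\label{examples}
Let $k\geq 1$.
\begin{itemize}
\item[(a)] There is a birational Fano contraction with a fiber $F$ of dimension $2k$, and a function on its target which vanishes to order $1$ at one point of $F$ and to order $2^{k+1}-1$ at another.
\item[(b)] There is a Fano contraction $X\to\mathbb{A}^1$ of relative dimension $k(2k+1)$ such that one fiber has a component of multiplicity $2^k$.
\end{itemize}
\end{theo}

Hence the constant $(d+1)^{2d}$ of Theorem \ref{comparison} is optimal up to a factor of order $\log d$ in the exponent. We do not determine the true order of growth in Corollary \ref{curve}. Our proofs use the smoothness of $X$, and they give no explicit constant for general $\epsilon$-lc pairs.

\subsection*{Methods and outline of the article}
Section 2 fixes the notation and lists the known results that we use.

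In Section 3 we prove Proposition \ref{chains} and Theorem \ref{comparison}. The variety $X$ may contain very few complete rational curves, so we work with holomorphic discs in the total space of $K_X$. We take a family of discs with two marked points, and we let these points collide. A collision imposes one condition, and it produces a tree of rational curves in a fiber of $f$. A tree of degree $e$ forces the limit disc to have contact of order at least $e$ with the zero section, which imposes $e$ conditions. Comparing the two counts bounds $e$.

Several parts of this argument have precedents. Colliding marked points is the method of the optimal bend-and-break of Jovinelly, Lehmann and Riedl \cite{JLR}. A related count, in which the moduli of the attached trees are ignored, is used for point descendants on Fano manifolds in \cite{OAI} and \cite[Lemma 2.4]{WU}. Our finite-dimensional space of discs is in the spirit of Drinfeld's model for arc spaces \cite{DRI}.

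We then propagate multiplicities along the chain, an idea that goes back to Nadel \cite{NAD}. The estimate along one curve is Proposition \ref{excess}: if the multiplicity of a divisor jumps at a point of a rational curve, then the curve has more deformations than expected. As these deformations stay in $F$, the jump is bounded in terms of $\dim F$.

Section 4 deals with contractions of fiber type, and contains the proofs of Theorem \ref{main} and Corollary \ref{curve}. In Section 5 we construct the toric examples of Theorem \ref{examples}.

\section{Preliminaries}

\subsection{Notations and Conventions}
All varieties are defined over $\CC$, and fibers are taken over closed points. The \emph{degree} of a complete curve $C\subset X$ is $-K_X\cdot C$. For a morphism $g\colon\PP^1\to X$ and a divisor $D$ we write $D\cdot g:=\deg g^*\mathcal{O}_X(D)$.

We denote by $\Hom(\PP^1,X;0\mapsto x)$ the scheme of morphisms sending $0$ to $x$. Its dimension at $[g]$ is at least $-K_X\cdot g$, see \cite[II.1.7]{KOL96}.

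Let $D$ be an effective divisor on $X$. Its log canonical threshold at $x$ is at least $1/\mult_xD$ \cite[Lemma 8.10]{KOL97}. Therefore, if $x$ lies on the center of a divisorial valuation $v$, then
\begin{equation}\label{skoda}
v(D)\leq A_X(v)\cdot\mult_xD.
\end{equation}

\subsection{Rational curves on the fibers}

\begin{theo}\label{known}
Let $f\colon X\to Y$ be a Fano contraction.
\begin{itemize}
\item[(a)] Every fiber of $f$ is rationally chain connected.
\item[(b)] Let $B$ be a smooth irreducible curve. A morphism $B\to Y$ whose image meets the open set over which $f$ is smooth lifts to a morphism $B\to X$.
\item[(c)] Let $g\colon\PP^1\to X$ have image in a fiber $F$, with $g(0)\neq g(\infty)$. Suppose that the space of morphisms with the same values at $0$ and $\infty$ has dimension at least $2$ at $[g]$. Then $g(0)$ and $g(\infty)$ lie on a connected, effective, non-integral $1$-cycle in $F$, with rational components and of degree $-K_X\cdot g$.
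\end{itemize}
\end{theo}

Part (a) is a case of \cite[Theorem 1.2]{HM}. Part (b) follows from \cite[Theorem 1.1]{GHS}, because Fano manifolds are rationally connected \cite{CAM,KMM}. Part (c) is Mori's bend-and-break \cite[Proposition 3.2]{DEB}, applied on a projective compactification of $f$. We also use that two-pointed stable maps of genus zero and bounded degree to the fibers of $f$ have a coarse moduli space which is proper over $Y$ \cite{FP}.

\subsection{Holomorphic discs}\label{discs}
Let $\DD\subset\CC$ be the open unit disc. For a complex manifold $W$, let $\cA(\overline\DD,W)$ be the space of continuous maps $\overline\DD\to W$ which are holomorphic on $\DD$. It is a separable complex Banach manifold, and its tangent space at $g$ consists of the continuous sections of $g^*T_W$ which are holomorphic on $\DD$ \cite[Theorem 1.1]{FOR}. We write $\cA:=\cA(\overline\DD,\CC)$.

We recall a standard consequence of the implicit function theorem. Let $\Phi$ be a holomorphic map from a Banach manifold to a Banach space. Suppose that $\Phi(g)=0$ and that $d\Phi_g$ is Fredholm of index $i$. Then near $g$ the set $\Phi^{-1}(0)$ is a finite-dimensional analytic set of dimension at least $i$. If $d\Phi_g$ is surjective, it is a manifold of dimension $i$.

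\section{Main results}

Throughout this section $F=f^{-1}(y)$ is a fiber of dimension $d\geq 1$ of a Fano contraction $f\colon X\to Y$. We may and do assume that $Y$ is affine.

Let $W$ be the total space of the line bundle $K_X$, and let $E\subset W$ be the zero section, which we identify with $X$. Then $W$ is smooth of dimension $N:=n+1$, it carries a nowhere vanishing $N$-form $\omega$, and $\mathcal{O}_W(E)|_E\cong\mathcal{O}_X(K_X)$. Set
\[
V:=\Spec\bigoplus_{k\geq0}H^0(X,-kK_X),
\]
and view $Y$ as the subvariety of $V$ defined by the elements of positive degree. Since $-K_X$ is $f$-ample, the natural morphism $\varphi\colon W\to V$ is projective. It restricts to $f$ on $E$, and to an isomorphism $W\setminus E\to V\setminus Y$.

Our first lemma provides one family of discs in which two marked points collide.

\begin{lemm}\label{wedge}
Let $x_1,x_2\in F$ be distinct, and let $L_i\subset W$ be the fiber of $W\to X$ over $x_i$. There are holomorphic germs $h\colon(\CC^2,0)\to(V,y)$ and $\sigma_1,\sigma_2\colon(\CC,0)\to(\CC^2,0)$ such that $h(\sigma_i(u))\in\varphi(L_i\setminus E)$ for $u\neq0$.
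\end{lemm}

\begin{proof}
By Theorem \ref{known} (a) there is a nodal chain $\Gamma=\Gamma_1\cup\dots\cup\Gamma_k$ of copies of $\PP^1$, with a morphism to $F$ which sends a smooth point of $\Gamma$ on $\Gamma_1$ to $x_1$ and a smooth point of $\Gamma$ on $\Gamma_k$ to $x_2$. We attach $L_1$ and $L_2$ at these points. This gives a nodal quasi-projective curve $\Gamma^+$ with a proper morphism to $W$. Together with a locally closed embedding $\Gamma^+\to\PP^M$, this morphism embeds $\Gamma^+$ as a closed subscheme of $W\times\PP^M$.

A nodal curve in a smooth quasi-projective variety of dimension at least $3$ lies on a smooth hypersurface section of any sufficiently large degree \cite{KA}. Applying this repeatedly, we find a smooth surface $S\subset W\times\PP^M$ containing $\Gamma^+$. If the degrees are large, adjunction gives $K_S\cdot\Gamma_i\geq0$, so that $\Gamma_i^2\leq-2$ for all $i$. Thus $\Gamma$ is a Hirzebruch--Jung string. It contracts to a normal surface germ, which is a quotient of $(\CC^2,0)$ by a finite cyclic group \cite[III.5]{BHPV}.

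The map $S\to W\to V$ sends $\Gamma$ to $y$, so it factors through this contraction. Composing with the quotient map we obtain $h$. We take for $\sigma_i$ a parametrization of a branch of the preimage of $L_i$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{chains}}]
Let $x_1,x_2\in F$ be distinct. Choose $d$ holomorphic functions near $x_i$ whose common zero set meets $F$ only at $x_i$, and intersect this zero set with a small ball around $x_i$. Since $f$ is proper, there is a Euclidean neighborhood $Y_0$ of $y$ over which we obtain closed analytic subsets
\[
Z_1,Z_2\subset f^{-1}(Y_0),\qquad Z_1\cap Z_2=\emptyset,\qquad Z_i\cap F=\{x_i\},
\]
each locally defined by $d$ equations. Let $\widetilde Z_i\subset W$ be the preimage of $Z_i$. It contains $L_i$, and $\varphi(\widetilde Z_i)$ is analytic near $y\in V$ because $\varphi$ is proper. We divide the proof into four steps.

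\smallskip
\noindent\textbf{Step 1}. \emph{We construct an analytic family of discs in $V$.}

Take $h,\sigma_1,\sigma_2$ as in Lemma \ref{wedge}. Choose a morphism $\pi\colon V\to\CC^N$ which is \'etale at some point $h(\sigma_1(u))$ with $u\neq 0$. Define a regular function $J$ on $W$ by
\[
(\pi\circ\varphi)^*(dw_1\wedge\dots\wedge dw_N)=J\omega,
\]
and set $V^*:=V\setminus(Y\cup\varphi(\{J=0\}))$. Then $\pi$ is \'etale on $V^*$, and $h^{-1}(V\setminus V^*)$ is a proper analytic subset of $(\CC^2,0)$.

Choose linear coordinates $(z,s)$ on $\CC^2$ such that the line $\{s=0\}$ is not contained in this subset and $s\circ\sigma_1$, $s\circ\sigma_2$ are not constant. After ramified reparametrizations we have $\sigma_i(u)=(z_i(u),u^l)$, with the same $l$ for $i=1,2$. Put $h_u(z):=h(z,u^l)$. Rescaling $z$, we may assume that $h_u$ is defined on $\{|z|<2\}$ for small $u$, and that $h_0(z)\in V^*$ for $0<|z|<2$. Let $g_0$ be the lift of $h_0$ to $W$, and set $j:=\ord_0(J\circ g_0)$.

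Let $\mathcal{P}$ be the space of polynomial maps $\CC\to\CC^N$ of degree at most $j+2d$, and let $U$ be a small ball around the origin of $\CC\times\mathcal{P}$. For $\lambda=(u,p)\in U$ put
\[
c_\lambda:=\pi\circ h_u+p.
\]
On the annulus $\{1/2\leq|z|\leq3/2\}$ the map $c_\lambda$ has a unique lift $h_\lambda$ to $V^*$ close to $h_0$, and it depends holomorphically on $\lambda$. Let $\Sigma\subseteq U$ be the set of $\lambda$ such that $h_\lambda$ extends holomorphically to $\DD$. If we embed $V$ in an affine space, $\Sigma$ is defined by the vanishing of the negative Laurent coefficients of $h_\lambda$. So $\Sigma$ is an analytic set, and it contains the points $(u,0)$. By Cauchy's formula, $(\lambda,z)\mapsto h_\lambda(z)$ is a holomorphic map $\Sigma\times\DD\to V$.

For $\lambda\in\Sigma$ let $g_\lambda\colon\overline\DD\to W$ be the lift of $h_\lambda$, which exists because $\varphi$ is proper. Note that $g_\lambda$ need not depend continuously on $\lambda$. It does so on the unit circle, hence $J\circ g_\lambda$ has exactly $j$ zeros in $\DD$, counted with multiplicity.

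\smallskip
\noindent\textbf{Step 2}. \emph{The set $\cM:=\{(\lambda,g_\lambda)\mid\lambda\in\Sigma\}\subset U\times\cA(\overline\DD,W)$ is a manifold of dimension $\mu:=\dim U-j$, and
\[
\cN:=\{(\lambda,g_\lambda,z)\in\cM\times\DD\mid\ord_z(g_\lambda^*E)\geq2d+1\}
\]
is empty or a manifold of dimension $\mu-2d$.}

By uniqueness of nearby lifts on the annulus, $\cM$ is open in the zero set of
\[
\Psi\colon U\times\cA(\overline\DD,W)\to\cA^N,\qquad\Psi(\lambda,g):=\pi\circ\varphi\circ g-c_\lambda.
\]
Fix $\lambda\in\Sigma$ and trivialize $g_\lambda^*T_W$. The differential of $\pi\circ\varphi$ along $g_\lambda$ becomes a square matrix $B$, holomorphic near $\overline\DD$ and invertible on the unit circle, whose determinant has $j$ zeros in $\DD$. Hence $B\colon\cA^N\to\cA^N$ is injective, with cokernel of dimension $j$. Its image contains $q\cA^N$, where $q$ is the monic polynomial of degree $j$ with these zeros. We have
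\[
d\Psi(\dot u,\dot p,\xi)=B\xi-\dot p-\dot u\,\partial_uc_\lambda.
\]
Division by $q$ shows that $d\Psi$ is surjective, and its index is $\dim U-j$. This proves the first claim.

Now take $z_0\in\DD$ and $\xi_0\in\cA^N$. Dividing by $q\cdot(z-z_0)^{2d+1}$, we can write
\[
B\xi_0=\dot p+(z-z_0)^{2d+1}q\,\eta,\qquad\dot p\in\mathcal{P},\quad\eta\in\cA^N.
\]
Put $\xi:=\xi_0-(z-z_0)^{2d+1}B^{-1}(q\eta)$. Then $(0,\dot p,\xi)$ is tangent to $\cM$, and $\xi$ has the same $2d$-jet at $z_0$ as $\xi_0$. So tangent vectors to $\cM$ realize all $2d$-jets at $z_0$. Since $E$ is smooth, the $2d+1$ equations which locally define $\cN$ in $\cM\times\DD$ have independent differentials, and the second claim follows.

\smallskip
\noindent\textbf{Step 3}. \emph{We find collisions at which the contact with $E$ is at most $2d$.}

Consider the germ at the origin of the analytic set
\[
\cT_0:=\{(\lambda,z_1,z_2)\in\Sigma\times\DD^2\mid h_\lambda(z_i)\in\varphi(\widetilde Z_i)\text{ for }i=1,2\}.
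\]
It contains the points $\tau(u):=((u,0),z_1(u),z_2(u))$. For $u\neq0$ we have $g_{(u,0)}(z_i(u))\in L_i\setminus E\subset\widetilde Z_i$. The conditions $g_\lambda(z_i)\in\widetilde Z_i$ are locally given by $2d$ equations on $\cM\times\DD^2$, and their solutions map injectively and holomorphically to $\cT_0$. Therefore $\cT_0$ has dimension at least $\mu+2-2d$ at $\tau(u)$. It follows that the germ $\cT_0$ has an irreducible component $\cT$, of dimension at least $\mu+2-2d$, which contains $\tau(u)$ for arbitrarily small $u\neq0$.

Let $\cT^\circ\subset\cT$ be the subset where neither $h_\lambda(z_1)$ nor $h_\lambda(z_2)$ lies in $Y$. Its complement is a proper analytic subgerm, so $\cT^\circ$ is dense in a small representative of $\cT$. Since $\varphi$ is injective over $V\setminus Y$, we have $g_\lambda(z_i)\in\widetilde Z_i$ on $\cT^\circ$.

The analytic set $\cT\cap\{z_1=z_2\}$ contains the origin, where its dimension is at least $\mu+1-2d$. This is larger than the dimension of the second countable manifold $\cN$. Thus no neighborhood of the origin in this set is covered by the image of $\cN$. We conclude that there are points $b=(\lambda,z_0,z_0)\in\cT$, arbitrarily close to the origin, such that
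\begin{equation}\label{contact}
\ord_{z_0}(g_\lambda^*E)\leq2d.
\end{equation}

\smallskip
\noindent\textbf{Step 4}. \emph{Each such $b$ gives a rational tree of degree at most $2d$ meeting $Z_1$ and $Z_2$.}

Choose a holomorphic arc $t\mapsto(\lambda(t),\zeta_1(t),\zeta_2(t))$ in $\cT$, equal to $b$ at $t=0$ and lying in $\cT^\circ$ for $t\neq0$. Consider the holomorphic map $(t,z)\mapsto h_{\lambda(t)}(z)$ near $(0,z_0)$. Since $\varphi$ is projective and birational, after finitely many blow-ups of points over $(0,z_0)$ it lifts to a holomorphic map $G\colon S'\to W$. Write $\operatorname{div}(t)=\Delta+T$ on $S'$, where $\Delta$ is the strict transform of $\{t=0\}$ and $T$ is supported on the whole exceptional locus. Then $G|_\Delta=g_\lambda$.

The two sections $z=\zeta_i(t)$ lift to $S'$, and $G$ maps them into the disjoint closed sets $\widetilde Z_1$ and $\widetilde Z_2$. Hence $T$ is not empty, and $G(T)$ is a connected curve with rational components which meets both sets. It is contracted by $\varphi$. So it lies in $E=X$, in the fiber of $f$ over $h_\lambda(z_0)$, and it meets $Z_1$ and $Z_2$.

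Write $G^*E=E'+E''$, where $E''$ is exceptional and $E'$ is effective with no exceptional component. The divisor $E'$ does not contain $\Delta$, because $g_\lambda$ does not map into $E$. Counting intersections over $(0,z_0)$, we have $E'\cdot(\Delta+T)\geq0$ and $E''\cdot(\Delta+T)=0$. Therefore
\[
0\leq G^*E\cdot(\Delta+T)=\ord_{z_0}(g_\lambda^*E)+K_X\cdot G_*T.
\]
By \eqref{contact} we get $-K_X\cdot G_*T\leq2d$.

\smallskip
Finally let $b$ tend to the origin, so that $h_\lambda(z_0)$ tends to $y$. Mark on each tree a point mapping to $Z_1$ and a point mapping to $Z_2$. A subsequence of the resulting stable maps converges to a stable map to $F$, of genus zero and degree at most $2d$. Its marked points map to $Z_1\cap F=\{x_1\}$ and $Z_2\cap F=\{x_2\}$, so its image is the required curve.
\end{proof}

We turn to the behavior of multiplicities along a single curve. The next statement does not involve the contraction. For $m=1$ it is close to the usual estimate for deformations of a curve inside a hypersurface \cite[II.1]{KOL96}. Here the curve is allowed to lie in the singular locus of $D$.

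\begin{prop}\label{excess}
Let $X$ be a smooth variety, $D$ an effective divisor, and $g\colon\PP^1\to X$ a non-constant morphism with $g(0)=x$. Let $m$ be the multiplicity of $D$ at a general point of $g(\PP^1)$. If $k\geq0$ is an integer such that
\[
km<\mult_xD-D\cdot g,
\]
then $\dim_{[g]}\Hom(\PP^1,X;0\mapsto x)\geq-K_X\cdot g+k$.
\end{prop}

\begin{proof}
If $m=0$ then $D\cdot g\geq\mult_xD$, so the hypothesis forces $m\geq1$. The idea is to allow a pole of order $k$ in one coordinate, and then to show that no pole occurs.

Reparametrizing, we may assume that $\mult_{g(\infty)}D=m$. Choose coordinates $(w,t)\in\CC^{n-1}\times\CC$ centered at $g(\infty)$ such that the $t$-axis is not contained in the tangent cone of $D$. On a polydisc $\Omega=\Omega'\times\Omega''$ the divisor $D$ is defined by a Weierstrass polynomial
\[
Q(w,t)=t^m+a_1(w)t^{m-1}+\dots+a_m(w).
\]
Rescaling $z$, we may assume that $g$ maps $\{|z|\geq1/2\}\cup\{\infty\}$ into $\Omega$.

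Let $\mathcal{U}$ be a small connected neighborhood of $g|_{\overline\DD}$ in the Banach manifold of those $\gamma\in\cA(\overline\DD,X)$ with $\gamma(0)=x$. Each $\gamma\in\mathcal{U}$ maps the annulus $\{1/2\leq|z|\leq1\}$ into $\Omega$, so it has a Laurent expansion there. Let $\Phi(\gamma)\in z\cA^n$ be the sum of the terms of positive degree. The map $\Phi$ is holomorphic. If $\Phi(\gamma)=0$, then by the maximum principle $\gamma$ extends to a morphism $\PP^1\to X$.

The kernel and the cokernel of $d\Phi_g$ are the \v{C}ech groups $H^0$ and $H^1$ of $g^*T_X(-[0])$, for the covering of $\PP^1$ by the closed discs $\{|z|\leq1\}$ and $\{|z|\geq1/2\}$. Splitting the bundle and using Laurent series, one sees that they are the usual cohomology groups. So $d\Phi_g$ is Fredholm of index $\chi(g^*T_X(-[0]))=-K_X\cdot g$.

Let $\Lambda\subset z\cA^n$ be the $k$-dimensional space of the vectors $(0,\dots,0,b_1z+\dots+b_kz^k)$. By \S\ref{discs}, applied to $\Phi$ modulo $\Lambda$, the analytic set $\Phi^{-1}(\Lambda)$ has dimension at least $-K_X\cdot g+k$ at $g$. We claim that $\Phi^{-1}(\Lambda)=\Phi^{-1}(0)$ as sets. Granting this, it parametrizes a holomorphic family of pairwise distinct morphisms sending $0$ to $x$, and the proposition follows.

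Take $\gamma\in\Phi^{-1}(\Lambda)$. Then $w\circ\gamma$ extends holomorphically to $\{|z|\geq1/2\}\cup\{\infty\}$, with values in $\Omega'$, and $t\circ\gamma$ extends with a pole of order at most $k$ at $\infty$. Thus $Q\circ\gamma$ extends with a pole of order at most $km$.

The equation $Q$ trivializes $\mathcal{O}_X(D)$ on $\Omega$. We use it to glue $\gamma^*\mathcal{O}_X(D)$ on $\DD$ with the trivial bundle on $\{|z|>1/2\}\cup\{\infty\}$. The degree of the resulting line bundle on $\PP^1$ is continuous in $\gamma\in\mathcal{U}$, so it equals $D\cdot g$. The canonical section of $\mathcal{O}_X(D)$ and the function $Q\circ\gamma$ glue to a meromorphic section of this bundle. It vanishes to order at least $\mult_xD$ at $0$, and its only pole has order at most $km$. As $\mult_xD-km>D\cdot g$, the section is zero.

Hence $Q\circ\gamma\equiv0$. So $t\circ\gamma$ satisfies a monic equation whose coefficients are bounded near $\infty$, and it has no pole. This means that $\Phi(\gamma)=0$, as claimed.
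\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{comparison}}]
We may assume that $x\neq x'$. Consider the sequences of non-constant morphisms $g_1,\dots,g_r\colon\PP^1\to F$ for which there are points $x=x_0,x_1,\dots,x_r=x'$ with $g_i(0)=x_{i-1}$ and $g_i(\infty)=x_i$. Set $d_i:=-K_X\cdot g_i$. We choose a sequence with $\sum d_i$ minimal, and among these one with $r$ maximal. By Proposition \ref{chains} we have $\sum d_i\leq2d$, so $r\leq\lfloor2d/\iota\rfloor$. By minimality the points $x_i$ are distinct.

The space of morphisms sending $0$ to $x_{i-1}$ and $\infty$ to $x_i$ has dimension at most $1$ at $[g_i]$. Indeed, otherwise Theorem \ref{known} (c) allows us to replace $g_i$ by a chain of smaller degree, or by a chain of the same degree with more components.

Every morphism $\PP^1\to X$ sending $0$ to $x_{i-1}$ has image in $F$, because $Y$ is affine. Evaluating at $\infty$, we get
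\[
d_i\leq\dim_{[g_i]}\Hom(\PP^1,X;0\mapsto x_{i-1})\leq d+1.
\]
So the conclusion of Proposition \ref{excess} fails for $k=d+2-d_i\geq1$, and its hypothesis must fail too. If $m_i$ is the multiplicity of $D$ at a general point of $g_i(\PP^1)$, this gives
\[
\mult_{x_{i-1}}D\leq(d+2-d_i)\,m_i+D\cdot g_i\leq(d+2-\iota)\mult_{x_i}D.
\]
In the last step we used $d_i\geq\iota$, $D\cdot g_i\leq0$ and the upper semicontinuity of multiplicity. Combining these $r$ inequalities proves the theorem.
\end{proof}

\begin{rema}
The estimate along a single curve is sharp. Let $X$ be the total space of $\mathcal{O}_{\PP^d}(-a)$ with $1\leq a\leq d$, and let $F$ be the zero section. A line in $F$ has degree $d_1=d+1-a$. The $a$-th power of a linear form is a function on $X$. It has order $1$ at a general point of $F$, and order $a+1=d+2-d_1$ along a hyperplane of $F$.
\end{rema}

\section{Case of fiber type contractions}

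To use Theorem \ref{comparison} we need one point of the fiber where the multiplicity is small. When $\dim Y<\dim X$, such a point is provided by a section over a curve.

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Shrinking $Y$ around the generic point of the center of $P$, we may assume that $Y$ is affine. Choose a non-zero regular function $\psi$ on $Y$ which vanishes on this center, so that $a:=\ord_P(\psi)>0$. The divisor $D:=\operatorname{div}(f^*\psi)$ is effective and has degree zero on every complete curve.

Let $Y_1\to Y$ be a projective birational morphism, with $Y_1$ smooth, such that $P$ is a divisor on $Y_1$. Let $p\in P$ be a general point and let $y\in Y$ be its image. Then $P$ is smooth at $p$, the divisor of $\psi$ on $Y_1$ equals $aP$ near $p$, and $F:=f^{-1}(y)$ has dimension $d$. Take a smooth locally closed curve $B\subset Y_1$ which is transverse to $P$ at $p$, and whose image in $Y$ meets the open set over which $f$ is smooth. By Theorem \ref{known} (b) the morphism $B\to Y$ lifts to $X$. If $x'\in F$ is the image of $p$, then
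\[
\mult_{x'}D\leq\ord_p(\psi|_B)=a.
\]

Let now $v$ be a divisorial valuation with $v|_{\CC(Y)}=m\cdot\ord_P$. Since $f$ is proper, $v$ has a center on $X$, which maps onto the center of $P$. Therefore it contains a point $x\in F$. By \eqref{skoda} and Theorem \ref{comparison},
\[
ma=v(D)\leq A_X(v)\mult_xD\leq A_X(v)\,(d+1)^{2d}\,a.
\]
Hence $A_X(v)/m\geq(d+1)^{-2d}$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{curve}}]
By Theorem \ref{known} (b) the morphism $f$ has a section. It meets the fiber over $y$ at a point $x'$ with $\mult_{x'}(f^*y)=1$. We apply Theorem \ref{comparison} to $D=f^*y$. For the last assertion, note that $\iota>2d/(k+1)$ gives $\lfloor2d/\iota\rfloor\leq k$.
\end{proof}

\section{Toric Fano contractions with large multiplicities}

In this section we prove Theorem \ref{examples}. For toric varieties associated with unbounded polyhedra see \cite[Chapter 7]{CLS}.

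Let $\Pi\subset\mathbb{R}^n$ be a polyhedron with a vertex, defined by inequalities $\ell_i\geq0$, where the $\ell_i$ are affine functions with integer coefficients. We call $\Pi$ \emph{smooth} if exactly $n$ of the $\ell_i$ vanish at each vertex, and their linear parts form a basis of the dual lattice. In this case the toric variety $X_\Pi$ is smooth, and each $\ell_i$ which vanishes somewhere on $\Pi$ defines an invariant prime divisor $D(\ell_i)$.

The variety $X_\Pi$ is projective over the affine toric variety whose regular characters are the lattice points of the recession cone of $\Pi$. The order of such a character along $D(\ell_i)$ is the value on it of the linear part of $\ell_i$. If all the $\ell_i$ take the value $1$ at one lattice point, then $\Pi$ is a polyhedron of $-K_{X_\Pi}$, and we obtain a Fano contraction.

\begin{exem}\label{ex1}
This is a local version of Debarre's towers of projective bundles \cite{DEB99}. In $\mathbb{R}^{2k+1}$, with coordinates $t_0,\dots,t_k,w_1,\dots,w_k$, let $\Pi$ be defined by
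\[
t_0\geq0,\qquad t_i\geq0,\qquad w_i\geq0,\qquad1+2t_{i-1}-t_i-w_i\geq0\qquad(1\leq i\leq k).
\]
All these functions equal $1$ at $(1,\dots,1)$. For each $i\geq1$ the three functions with index $i$ have positive sum. So at a vertex $t_0$ vanishes, together with exactly two functions for each $i$. The corresponding matrix is block triangular with unimodular blocks, hence $\Pi$ is smooth.

The recession cone has dimension $2k+1$, so the contraction is birational. The fiber over the fixed point is the divisor $F=D(t_0)$, of dimension $2k$. The lattice point with $t_i=2^i$ and $w_i=0$ lies in the recession cone, and its character has divisor $\sum_{i=0}^k2^iD(t_i)$. This divisor has multiplicity $1$ at a general point of $F$, and multiplicity $2^{k+1}-1$ along the non-empty intersection of all the $D(t_i)$.
\end{exem}

\begin{exem}\label{ex2}
Set $r_i:=2(k+1-i)$ for $1\leq i\leq k+1$. Consider the affine space with coordinates $\alpha_1$ and $w_{il}$, for $1\leq i\leq k$ and $1\leq l\leq2r_i$, subject to $\sum_lw_{il}=2r_i$ for each $i$. Define
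\[
u_i:=w_{i1}+\dots+w_{ir_i}-r_i,\qquad\beta_i:=\alpha_i+u_i,\qquad\alpha_{i+1}:=\alpha_i+\beta_i-1\qquad(1\leq i\leq k).
\]
Let $\Pi$ be the polyhedron where all the $w_{il}$, $\alpha_i$ and $\beta_i$ are non-negative. These functions all equal $1$ at the point $\alpha_1=w_{il}=1$. We show that $\Pi$ is smooth.

For $1\leq i\leq k+1$, let $\Pi_i$ be the polyhedron in the coordinates $(\alpha_i,u_i,\dots,u_k)$ defined by $\alpha_{k+1}\geq0$ and by $\alpha_j\geq0$, $\beta_j\geq0$, $r_j\pm u_j\geq0$ for $i\leq j\leq k$. Its recession cone is the positive $\alpha_i$-axis. We prove by descending induction that $\Pi_i$ is smooth and that $\alpha_i\leq r_i$ at its vertices. This is clear for the half-line $\Pi_{k+1}$.

Let $i\leq k$ and put $\sigma:=\alpha_{i+1}+1$. Since $u_i=\sigma-2\alpha_i$, we can use $(\alpha_i,\alpha_{i+1},u_{i+1},\dots,u_k)$ as lattice coordinates. Then $\Pi_i$ projects onto $\Pi_{i+1}$, and the fiber over a point $p$ is the segment
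\[
\max\Big\{0,\frac{\sigma-r_i}{2}\Big\}\leq\alpha_i\leq\min\Big\{\sigma,\frac{\sigma+r_i}{2}\Big\},
\]
which has positive length. At the vertices of $\Pi_{i+1}$ we have $\sigma\leq r_{i+1}+1<r_i$. Take a vertex of $\Pi_i$, lying over $p$. There are two cases.
\begin{itemize}
\item[(1)] If $\sigma(p)\neq r_i$, at most one of the four new functions vanishes. So $p$ is a vertex, $\sigma(p)<r_i$, and the new vanishing function is $\alpha_i$ or $\beta_i$. It completes the basis at $p$ to a basis.
\item[(2)] If $\sigma(p)=r_i$, then $p$ is not a vertex. So it is interior to an edge, and two new functions vanish: either $\alpha_i$ and $r_i-u_i$, or $\beta_i$ and $r_i+u_i$. The edge is unbounded, hence parallel to the $\alpha_{i+1}$-axis. The linear parts of the functions vanishing on it therefore form a basis of the linear forms in $u_{i+1},\dots,u_k$. The two new functions complete it to a basis.
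\end{itemize}
In both cases $\alpha_i\leq\sigma\leq r_i$, and the induction is complete.

The polyhedron $\Pi$ is obtained from $\Pi_1$ by writing each of the functions $r_i\pm u_i$ as a sum of $r_i$ non-negative variables. A vertex of $\Pi$ has at most one non-zero variable in each of these groups, and lies over a vertex of $\Pi_1$. All the variables in a group vanish exactly when their sum does. It follows that $\Pi$ is smooth.

The recession cone of $\Pi$ is the positive $\alpha_1$-axis. We get a Fano contraction $X_\Pi\to\mathbb{A}^1$ with general fiber $\prod_{i=1}^k\PP^{2r_i-1}$, which has dimension $k(2k+1)$. The function $\alpha_{k+1}$ vanishes at the point of $\Pi$ given by $w_{il}=1$ and $\alpha_1=1-2^{-k}$, so it defines a prime divisor. The coefficient of $\alpha_1$ in $\alpha_{k+1}$ is $2^k$, and this is the multiplicity of $D(\alpha_{k+1})$ in the central fiber.
\end{exem}

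\begin{proof}[\textbf{Proof of Theorem \ref{examples}}]
Part (a) is Example \ref{ex1}, and part (b) is Example \ref{ex2}.
\end{proof}

\begin{rema}
Let $M(d)$ be the largest multiplicity of a component of a fiber, among Fano contractions of relative dimension $d$ onto a curve. Taking products of Example \ref{ex2} with projective spaces and using Corollary \ref{curve}, we find
\[
2^{\sqrt{d/2}-2}\leq M(d)\leq(d+1)^{2d}.
\]
We do not know whether $M(d)$ grows exponentially.
\end{rema}

\end{document}
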